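\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Index}{\operatorname{Index}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{maintheorem}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{maincorollary}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\numberwithin{equation}{section}

\title[Sharp index estimates for CMC hypersurfaces]{Sharp index estimates for the area of embedded hypersurfaces with constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

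\begin{abstract}
We prove that, in any closed Riemannian manifold of dimension $n+1\geq 4$, the Morse index of an embedded boundary with given constant mean curvature $H>0$ grows at least like the $n$-th power of its area. The exponent is optimal. For minimal hypersurfaces in positive Ricci curvature we obtain the power $n-1$. There is no upper bound on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The boundary of a region has constant mean curvature (CMC) when its area is stationary among regions of the same volume. Its index counts the independent volume preserving deformations that decrease area to second order. In the simply connected space forms, index zero forces the boundary to be a round sphere \cite{BCE}. In general one would like to know how large and how complicated a hypersurface of given index can be.

Lower bounds for the index of minimal hypersurfaces in terms of their topology were obtained by Ros \cite{Ros}, Savo \cite{Savo} and Ambrozio--Carlotto--Sharp \cite{ACS}, using harmonic forms as test functions. With this method Aiex--Hong \cite{AH} showed that the index of a CMC surface of large mean curvature in a closed $3$-manifold grows at least linearly with its genus. They point out that their argument is confined to surfaces.

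The index also controls area in $3$-manifolds. For minimal surfaces in positive scalar curvature this is due to Chodosh--Ketover--Maximo \cite{CKM}, and quantitative bounds were recently given by Caniato \cite{Can}. For CMC surfaces see Saturnino \cite{Sat} and Bourni--Sharp--Tinaglia \cite{BST}. In higher dimensions the compactness theorems of \cite{Sharp,BST} and the estimates of Song \cite{Song} take an area bound as a hypothesis.

In this paper we find the optimal relation between index and area for CMC boundaries in every ambient dimension $n+1\geq4$. We write $|\Sigma|$ for area and $|\Omega|$ for volume, and we measure mean curvature with respect to the inward normal. Our main theorem is:

\begin{maintheorem}{\ref{main}}
Let $M^{n+1}$, $n\geq3$, be a closed Riemannian manifold and let $H_0>0$. There is $c>0$ such that every smooth embedded boundary $\Sigma=\partial\Omega$ with constant mean curvature $H\geq H_0$ satisfies
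\[
\Index(\Sigma)+1\geq c\left(H\,\frac{|\Sigma|^{n}}{|\Omega|^{n-1}}+\frac{|\Sigma|^{n-1}}{|\Omega|^{n-2}}\right).
\]
If $\Ric_M>0$, the same holds for all $H\geq0$ with $c$ depending only on $M$.
\end{maintheorem}

The corresponding area estimate is:

\begin{maincorollary}{\ref{area}}
If $H\geq H_0$, then $|\Sigma|\leq C\big((\Index(\Sigma)+1)/H\big)^{1/n}$ with $C=C(M,H_0)$.
\end{maincorollary}

The exponent cannot be lowered, in any dimension and for any $H>0$:

\begin{maintheorem}{\ref{sharp}}
Let $n\geq3$ and $H>0$. For large $k$, the supremum of the areas of connected embedded boundaries in $\real^{n+1}/\Z^{n+1}$ with mean curvature $H$ and index at most $k$ lies between two positive constant multiples of $k^{1/n}$.
\end{maintheorem}

For minimal hypersurfaces we obtain:

\begin{maincorollary}{\ref{minimal}}
If $M^{n+1}$, $n\geq3$, is closed and $\Ric_M>0$, then every closed embedded minimal hypersurface of Morse index $k$ has area at most $C(M)(k+1)^{1/(n-1)}$.
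\end{maincorollary}

We do not claim that this last exponent is optimal. For $n\leq6$ the min-max hypersurfaces of Zhou \cite{Zhou} show that the optimal exponent is at least $1/(n+1)$.

The reason for the power $n$ is the following. If $|\Sigma|$ is large, then most of $\Sigma$ bounds layers of $\Omega$ of thickness at most about $\ell=|\Omega|/|\Sigma|$. The pressure $H$ pushes the two faces of a layer apart, and necks must hold them together. A catenoidal neck of size $\ell$ carries a force of order $\ell^{n-1}$ and contributes one to the index. So the index should be at least of order $H|\Sigma|/\ell^{n-1}$.

The difficulty is to show that the stable part of $\Sigma$ carries no appreciable force. Curvature estimates for stable hypersurfaces fail for $n\geq7$, and we have no bound on area ratios. We use two tools instead. The first is a thickness function whose logarithm is strictly superharmonic up to a term of higher order in the curvature (Lemma \ref{gap}). It modifies the inscribed radius used by Andrews \cite{And} and Brendle \cite{Bre} so as to reverse the sign of the term $|A|^2$. The second is a separation lemma: a stable hypersurface on which a function of small energy passes from $0$ to $1$ must split into components accordingly (Lemma \ref{separation}). It combines the Bochner argument of Cao--Shen--Zhu \cite{CSZ} with an iteration of De Giorgi type, a technique applied to stable hypersurfaces by Bellettini \cite{Bel}. We also use the integral estimates of Schoen--Simon--Yau \cite{SSY} and, as in \cite{Song}, coverings at the scale of the stability radius.

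Section 2 fixes notation and collects consequences of stability. Section 3 contains the proof of the main theorem. In Section 4 we construct the examples in flat tori and treat minimal hypersurfaces.

\section{Preliminaries}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n+1\geq4$ and $\Omega\subset M$ is a region with smooth nonempty boundary $\Sigma$, which need not be connected. Let $N$ be the inward unit normal, $A=-\overline\nabla N$ the shape operator and $H=\operatorname{tr}A$, which we assume constant. The symbols $\nabla$, $\Delta$ and all integrals refer to $\Sigma$. We assume that
\begin{equation}\label{hyp}
H\geq H_0>0,\qquad\text{or}\qquad H\geq0\ \text{ and }\ \Ric_M>0.
\end{equation}
The positive constants $c,C$ depend only on $M$ and, in the first case, on $H_0$.

The index of $\Sigma$ is the index of
\[
Q(f)=\int|\nabla f|^2-\big(|A|^2+\Ric_M(N,N)\big)f^2
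\]
on functions of mean zero. We call $\Sigma$ \emph{stable in} an open set $O\subset M$ if $Q(f)\geq0$ for all $f$ compactly supported in $\Sigma\cap O$, with no condition on the mean. Thus $\Sigma$ is unstable in at most $\Index(\Sigma)+1$ members of any family of disjoint open sets.

We work below the scale
\[
r_0=\frac{c_0}{1+H},
\]
where $c_0$ is a small constant. If $B=B(p,r)$ is a ball of $M$, then $\lambda B=B(p,\lambda r)$. The $r$-neighbourhood of $D\subset M$ is denoted by $D_r$.

After embedding $M$ isometrically in a Euclidean space, the Michael--Simon inequality \cite{MS} gives, for Lipschitz functions $f$ on $\Sigma$,
\begin{align}
\|f\|_{\frac n{n-1}}&\leq C\int|\nabla f|+(1+H)|f|,\label{MS1}\\
\|f\|_{\frac{2n}{n-2}}^2&\leq C\int|\nabla f|^2+(1+H)^2f^2.\label{MS2}
\end{align}
Let $B=B(p,r)$ with $r\leq r_0$. By the monotonicity formula,
\begin{equation}\label{mono}
\text{each component of $\Sigma\cap2B$ that meets $B$ has area at least $cr^n$.}
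\end{equation}
Also $\Delta\operatorname{dist}(p,\cdot)^2\geq n$ on $\Sigma\cap2B$, and integration by parts gives
\begin{equation}\label{poincare}
\int f^2\leq Cr^2\int|\nabla f|^2\qquad\text{for }f\in W^{1,2}_0(\Sigma\cap2B).
\end{equation}
None of these statements requires an upper bound on area, and neither does the next lemma. We set $\gamma=2/n$.

\begin{lemma}\label{stable}
Suppose that $\Sigma$ is stable in $2B=B(p,2r)$, $r\leq r_0$.
\begin{itemize}
\item[(a)] If $U$ is a union of components of $\Sigma\cap2B$, then
\[
\int_{U\cap B}|A|^{4+\gamma}\leq Cr^{-2-\gamma}\int_U(1+|A|^2).
\]
\item[(b)] If $t'<t\leq2r$ and $v$ is harmonic on $\Sigma\cap B(p,t)$, then
\[
\|\nabla v\|^2_{L^{2n/(n-2)}(\Sigma\cap B(p,t'))}\leq\frac{C}{(t-t')^2}\int_{B(p,t)}|\nabla v|^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We follow \cite{SSY}. Let $G$ be $(1+|A|^2)^{1/2}$ or $(\varepsilon+|\nabla v|^2)^{1/2}$. In both cases
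\[
G\Delta G\geq\tfrac1n|\nabla G|^2-(|A|^2+H|A|+C)G^2.
\]
In the first case this follows from Simons' identity and the inequality $|\nabla A|^2\geq(1+\frac1n)|\nabla|A||^2-C$. The latter holds as in \cite{SSY}, because $\nabla A$ is totally symmetric and trace free up to a bounded tensor. In the second case it follows from Bochner's formula, the refined Kato inequality and the Gauss equation.

Let $\beta\in\{1,1+\frac1n\}$ and $b=(\beta-1+\frac1n)/\beta$. For $\zeta$ of compact support, integration by parts gives
\[
(1+b)\int\zeta^2|\nabla G^\beta|^2\leq\beta\int(|A|^2+H|A|+C)G^{2\beta}\zeta^2+2\int G^\beta|\zeta||\nabla G^\beta||\nabla\zeta|.
\]
We have $1+b>\beta$ because $(\beta-1)^2<1/n$. Hence $Q(G^\beta\zeta)\geq0$ and Young's inequality yield
\begin{equation}\label{cacc}
\int\big(|\nabla G^\beta|^2+|A|^2G^{2\beta}\big)\zeta^2\leq C\int G^{2\beta}\big(|\nabla\zeta|^2+r^{-2}\zeta^2\big).
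\end{equation}
Part (b) follows from \eqref{cacc} with $\beta=1$ and \eqref{MS2}, on letting $\varepsilon\to0$. For (a) take $\beta=1+\frac1n$ and $\zeta=\eta^{1+\gamma/2}1_U$, where $\eta$ is a cutoff between $B$ and $2B$. Then
\[
\int_UG^{4+\gamma}\eta^{2+\gamma}\leq\frac C{r^2}\int_UG^{2+\gamma}\eta^\gamma\leq\frac12\int_UG^{4+\gamma}\eta^{2+\gamma}+\frac C{r^{2+\gamma}}\int_UG^2.\qedhere
\]
\end{proof}

\section{Main results}

We first define the thickness of $\Omega$ at a point of $\Sigma$. For $x,y\in\Sigma$ at distance less than $2r_0$, put $v=\exp_x^{-1}y$ and $z=\langle v,N(x)\rangle$. Set
\[
F(x,y)=\frac{|v|^3}{z^2}+3z\quad\text{if }z>0,\qquad W(x)=\min\Big\{r_0,\inf_yF(x,y)\Big\}.
\]
Since $\Sigma$ is compact and embedded, $z\leq C_\Sigma|v|^2$. Together with $F\geq|v|$, this shows that $\{F\leq r_0\}$ is a compact subset of the open set on which $F$ is defined and smooth. Hence $W$ is positive and Lipschitz, and it is locally semiconcave on $\{W<r_0\}$.

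\begin{lemma}\label{gap}
If $c_0$ is small, then on $\{W<r_0\}$ we have, in the sense of distributions,
\[
\Delta\log W\leq-c\Big(1+|A|^2+|\nabla\log W|^2+\frac HW\Big)+CW^{2+\gamma}|A|^{4+\gamma}.
\]
\end{lemma}

\begin{proof}
By semiconcavity it is enough to prove the inequality at each point $x$ for a smooth function $\Psi\geq W$ with $\Psi(x)=W(x)$.

Let $y$ attain the infimum. Take normal coordinates at $x$ in which $N(x)=e_{n+1}$ and $v=z(te_1+e_{n+1})$ with $t\geq0$. Put $\sigma=(1+t^2)^{1/2}$ and $f(t)=\sigma^3+3$, so that
\[
|v|=z\sigma,\qquad W=zf,\qquad f'=3t\sigma,\qquad f''=3(2\sigma^2-1)/\sigma.
\]
Regarding $F$ as a function of the two vectors $v$ and $N$, we have
\[
F_v=f'e_1+(f-tf')e_{n+1}=m(\sin\alpha\,e_1+\cos\alpha\,e_{n+1}),\qquad F_N=(3-2\sigma^3)v.
\]
Here $m=|F_v|$ is comparable to $\sigma^3$, $1-\cos\alpha\leq Ct^2/\sigma^2$, and
\begin{equation}\label{fm}
f^2-m^2=tf'(6-\sigma^3).
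\end{equation}
Set $q=f'/W$. We will use
\begin{equation}\label{sizes}
t^2\leq t\sigma\leq qW,\qquad\sigma^2|v|\leq W.
\end{equation}

The set of $v'\in T_xM$ with $\langle v',N\rangle>0$ and $F(v',N)<W$ is connected and contains the small positive multiples of $N$. Its image under $\exp_x$ misses $\Sigma$. So this image lies in $\Omega$, and its boundary touches $\Sigma$ at $y$. Therefore $-F_v$ points into $\Omega$ at $y$, and $T_y\Sigma$ is spanned by
\[
\xi_1=\cos\alpha\,e_1-\sin\alpha\,e_{n+1},\qquad\xi_i=e_i\quad(2\leq i\leq n).
\]
Choose a linear isometry $I:T_x\Sigma\to T_y\Sigma$ with $Ie_i=\xi_i+O(|v|^2)$, and define
\[
\Psi(\exp^\Sigma_xX)=F\big(\exp^\Sigma_xX,\exp^\Sigma_y(IX)\big).
\]

\emph{Step 1: flat ambient metric.} Here we take $Ie_i=\xi_i$. Let dots denote derivatives along the geodesic of $\Sigma$ in the direction $e_i$. Since $H$ is constant,
\begin{equation}\label{dots}
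\dot v=\xi_i-e_i,\quad\dot N=-Ae_i,\quad\sum_i\ddot v=-H\Big(\frac{F_v}m+N\Big),\quad\sum_i\ddot N=-|A|^2N.
\end{equation}
With $w=\xi_1-e_1$, the chain rule gives
\begin{align*}
\partial_i\Psi&=-f'\delta_{i1}-(3-2\sigma^3)ztA_{1i},\\
\Delta\Psi&=-Hm(1+\cos\alpha)+F_{vv}(w,w)-2F_{vN}(w,Ae_1)\\
&\qquad+6\sigma^3zt^2|Ae_1|^2-(3-2\sigma^3)z|A|^2.
\end{align*}
Let $\kappa=w_1-tw_{n+1}=f/m-1$. By \eqref{fm} we have $|\kappa|\leq Ct^2/\sigma^2$. Moreover
\begin{align*}
F_{vN}(w,Ae_1)&=\big[(3-2\sigma^3)(\cos\alpha-1)-6\sigma t^2\kappa\big]A_{11}=O(tf'|A|),\\
\frac{F_{vv}(w,w)}W&=\frac{f''\kappa^2}{zW}=\vartheta q^2,\qquad\text{where }\ \vartheta=\frac{ff''t^2(6-\sigma^3)^2}{m^2(f+m)^2}.
\end{align*}

We claim that $\vartheta\leq5/6$. If $\sigma^3\leq6$, we use $m\geq f'$ and $m\geq f/\sigma$, the latter by Euler's identity. This gives
\[
\vartheta\leq\frac13\cdot\frac{2\sigma^2-1}{\sigma(\sigma+1)^2}\cdot\frac{(6-\sigma^3)^2}f\leq\frac13\cdot\frac25\cdot\frac{25}4=\frac56.
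\]
The bound $2/5$ amounts to $2(\sigma-2)^2(\sigma+1)\geq3-2\sigma$, which holds for $\sigma\geq1$. If $\sigma^3\geq6$, then \eqref{fm} gives $m\geq f$ and $m^2\geq f^2+2\sigma^3(\sigma^3-6)\geq3(\sigma^3-6)^2$. Since $f''t^2\leq6f$, we get $\vartheta\leq1/2$. This proves the claim.

Finally, $(3-2\sigma^3)/f\geq\frac14-Ct^2$. We conclude that $|\nabla\log\Psi|\leq q+Ct|A|$ and
\begin{equation}\label{flat}
\Delta\log\Psi\leq-\frac{q^2}6-\frac{|A|^2}4-m(1+\cos\alpha)\frac HW+C\big(qt|A|+t^2|A|^2\big).
\end{equation}

\emph{Step 2: general ambient metric.} We write $v$ and $N$ in the orthonormal frame that is parallel along rays from $x$. Then $\exp_{x'}^{-1}y'-(y'-x')$ vanishes to third order at $x'=y'=0$. Since $H|v|\leq1$, the formulas \eqref{dots} acquire the following errors: $O(|v|^2)$ in $\dot v$, a vector $\mathcal R=O(|v|)$ in $\sum\ddot v$, and a bounded vector orthogonal to $N$ in $\sum\ddot N$. The second variation formula for $\frac12|v|^2=\frac12\operatorname{dist}^2$ shows that
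\[
\langle\mathcal R,v\rangle=|v|^2\big(-\Ric_M(N,N)+O(t+|v|+H|v|)\big).
\]
From the formula for $F$ we have
\[
\frac{F_v}W=\frac v{|v|^2}+O\Big(\frac t{|v|}\Big),\qquad\frac{|F_{vv}|}W\leq\frac C{z^2},
\]
and, for unit vectors $Y\perp N$,
\[
\frac{|F_{vN}(\cdot,Y)|}W\leq\frac{C\sigma}z,\qquad\frac{|\langle F_N,Y\rangle|}W\leq Ct.
\]
Also $|w|\leq Ct/\sigma$ and $H\leq\sqrt n|A|$. So the errors change $\nabla\log\Psi$ by $O(\sigma|v|)$, and they change $\Delta\log\Psi$ by
\[
-\Ric_M(N,N)+O\big(t\sigma+\sigma^2|v|(1+|A|)\big).
\]
By \eqref{sizes}, the two remainders are $O(W)$ and $O(W(1+q+|A|))$.

\emph{Step 3: conclusion.} By \eqref{sizes}, $t^2|A|^2\leq\varepsilon q^2+C_\varepsilon W^2|A|^4$. If $t\leq1$, then $m\cos\alpha=3+\sigma(1-2t^2)\geq1$. If $t\geq1$, then $q^2\geq W^{-2}\geq H/W$. Thus \eqref{flat} and Step 2 give
\[
\Delta\log\Psi\leq-\Ric_M(N,N)-c\Big(|A|^2+|\nabla\log\Psi|^2+\frac HW\Big)+C\big(W+W^2|A|^4\big),
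\]
with constants independent of $c_0$. In either case of \eqref{hyp}, the quantity $\Ric_M(N,N)+cH/(2W)-CW$ has a positive lower bound when $c_0$ is small. It remains to use $W^2|A|^4\leq\varepsilon|A|^2+C_\varepsilon W^{2+\gamma}|A|^{4+\gamma}$.
\end{proof}

The part of $\Sigma$ where $\Omega$ is thick is controlled by volume.

\begin{lemma}\label{thick}
If $0<\ell\leq r_0$ and $D\subset M$ is open, then $|\{W\geq\ell\}\cap D|\leq C|\Omega\cap D_\ell|/\ell$.
\end{lemma}

\begin{proof}
We have $F\leq7|v|$ when $v$ makes an angle of at most $\pi/3$ with $N$. So if $W(x)\geq\ell$, then $\Omega$ contains the open geodesic cone with vertex $x$, axis $N(x)$, angle $\pi/3$ and radius $\ell/7$.

Consider the points of $\{W\geq\ell\}$ in a ball of radius $\ell/100$ whose normals, in normal coordinates, are within $\pi/20$ of a fixed direction. None of them lies in the cone of another, so they lie on a Lipschitz graph of bounded slope. A bounded number of directions suffices, so $\{W\geq\ell\}$ has area at most $C\ell^n$ in the ball.

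Now take a maximal $\ell/100$-separated subset of $\{W\geq\ell\}\cap D$. The cones at its points have volume at least $c\ell^{n+1}$, have bounded overlap, and lie in $\Omega\cap D_\ell$. So the subset has at most $C|\Omega\cap D_\ell|\ell^{-n-1}$ points.
\end{proof}

The next two lemmas replace the Neumann--Poincar\'e inequality, which is not available to us without an area bound.

\begin{lemma}\label{support}
Let $B=B(p,r)$, $r\leq r_0$, and let $U$ be a union of components of $\Sigma\cap2B$. If $f\geq0$ is Lipschitz on $U$ and $|\{f>0\}|\leq\delta r^n$ with $\delta\leq c$, then
\[
r^{-2}\int_{U\cap B}f^2\leq C\delta^{2/n}\int_U|\nabla f|^2.
\]
\end{lemma}

\begin{proof}
For almost every $t>0$ the set $\{f>t\}$ has finite perimeter $P$ in $U$. Let $m(s)=|\{f>t\}\cap B(p,s)|$. By \eqref{MS1}, in which the last term is absorbed because $\delta$ is small, $m^{(n-1)/n}\leq C(P+m')$ for almost every $s<2r$. If $m(3r/2)^{(n-1)/n}>2CP$, then $(m^{1/n})'\geq c$ on $(3r/2,2r)$, which contradicts $m\leq\delta r^n$. Hence $m(3r/2)\leq CrP$. Integrating in $t$,
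\[
\int_{U\cap\frac32B}f\leq Cr\int_U|\nabla f|\leq Cr^{1+n/2}\|\nabla f\|_2.
\]
Let $\eta$ be a cutoff between $B$ and $\frac32B$ and put $Y=\|f\eta^{1+n/2}\|_{2n/(n-2)}$. By \eqref{MS2}, H\"older's inequality and the last display,
\[
Y^2\leq C\|\nabla f\|_2^2+\frac C{r^2}\int_Uf^2\eta^n\leq C\|\nabla f\|_2^2+C\|\nabla f\|_2^{\frac4{n+2}}Y^{\frac{2n}{n+2}}.
\]
So $Y\leq C\|\nabla f\|_2$. Finally, $\int_{U\cap B}f^2\leq(\delta r^n)^{2/n}Y^2$.
\end{proof}

\begin{lemma}\label{separation}
Suppose that $\Sigma$ is stable in $2B=B(p,2r)$, $r\leq r_0$. Let $f:\Sigma\cap2B\to[0,1]$ be Lipschitz, and let $E,a>0$ satisfy
\[
\int_{2B}|\nabla f|^2\leq Er^{n-2},\qquad|\{0<f<1\}|\leq ar^n,\qquad\mu:=E+2\sqrt{Ea}\leq c.
\]
Then there is a union $U$ of components of $\Sigma\cap B$ such that
\[
|U\cap\{f=0\}|+|((\Sigma\cap B)\setminus U)\cap\{f=1\}|\leq C\mu r^n.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$. For a function $h$ with values in $[0,1]$, write $J(h)=\int|\nabla h|^2+|\{0<h<1\}|$. Let $k=\lceil\sqrt{a/E}\,\rceil$. The average of $J$ over the functions $\min\{1,(kf-i)_+\}$, $0\leq i<k$, is at most $kE+a/k\leq\mu$. So one of them, say $f_0$, has $J(f_0)\leq\mu$. It agrees with $f$ wherever $f\in\{0,1\}$. We call this operation sharpening.

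Let $\Sigma_j=\Sigma\cap B(p,1+2^{-j})$ and $\mu_0=\mu$. Suppose that $f_j$ is defined on $\Sigma_j$ with $J(f_j)\leq\mu_j\leq1$. Let $v$ be harmonic with $v-f_j\in W_0^{1,2}(\Sigma_j)$. Then $\int|\nabla v|^2\leq\mu_j$, and $\int(v-f_j)^2\leq C\mu_j$ by \eqref{poincare}. Hence the set
\[
Z_j=\{0<f_j<1\}\cup\{|v-f_j|\geq1/3\}
\]
has area at most $C\mu_j$. The function $h=\min\{1,(3v-1)_+\}$ agrees with $f_j$ outside $Z_j$, and $\{0<h<1\}\subset Z_j$. By H\"older's inequality and Lemma \ref{stable}(b),
\[
\int_{\Sigma_{j+1}}|\nabla h|^2\leq C4^j|Z_j|^{2/n}\mu_j\leq C4^j\mu_j^{1+2/n}.
\]
Sharpening $h$ on $\Sigma_{j+1}$ gives a function $f_{j+1}$ that agrees with $f_j$ outside $Z_j$ and satisfies
\[
J(f_{j+1})\leq\mu_{j+1}:=C4^j\mu_j^{1+1/n}.
\]
If $\mu$ is small, induction gives $\mu_j\leq4^{-nj}\mu$. Therefore $f_j$ converges almost everywhere on $\Sigma\cap B$ to a function $\chi$ with values in $\{0,1\}$, and $|\{\chi\neq f_0\}|\leq\sum_j|Z_j|\leq C\mu$. Since $\nabla f_j\to0$ in $L^2$, the function $\chi$ is locally constant. Take $U=\{\chi=1\}$.
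\end{proof}

The following proposition is the main step. We integrate Lemma \ref{gap} over the thin part of $\Sigma$, after discarding the local components on which the thin part has both little area and little energy. The resulting errors at one scale are a small fraction of the good terms at that scale and the next.

\begin{proposition}\label{key}
Let $K=\Index(\Sigma)+1+|\Sigma|r_0^{-n}$. For every $0<\rho\leq r_0$ and every open set $D\subset M$,
\[
|\Sigma\cap D|\leq C\frac{|\Omega\cap D_\rho|}\rho+CK\frac{\rho^{n-1}}{\rho+H}.
\]
\end{proposition}

\begin{proof}
We will choose $\delta$ small and then $\Lambda$ large. Until that choice is made, the constants $C$ do not depend on them. Put $\tau=\Lambda^{-1-\gamma/2}$ and $[t]=\min\{1,\max\{0,\log_2t\}\}$.

\emph{Step 1: definitions at scale $\rho$.} The function
\[
s(p)=\sup\{r\leq r_0:\Sigma\text{ is stable in }B(p,r)\}
\]
is positive and $1$-Lipschitz on $M$. Define
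\begin{gather*}
R=\min\{s,\rho\},\qquad u=\Big[\frac R{\Lambda W}\Big],\qquad\cS=uW^{2+\gamma}|A|^{4+\gamma},\\
\cE=|\nabla u|^2+u\Big(1+|A|^2+|\nabla\log W|^2+\frac HW\Big).
\end{gather*}
Choose a maximal family of balls $B_i=B(p_i,r_i)$, with $p_i\in\Sigma$ and $r_i=R(p_i)/100$, such that the balls $\frac14B_i$ are disjoint. The $B_i$ cover $\Sigma$, and $\Sigma$ is stable in $100B_i$. On $50B_i$ the function $R$ is comparable to $r_i$, so the balls $50B_i$ have bounded overlap. By Lemma \ref{thick},
\begin{equation}\label{band}
|\{u<1\}\cap50B_i|\leq C\Lambda r_i^n.
\end{equation}

Call $i$ \emph{exceptional} if $s(p_i)<200\rho$. In that case $s(p_i)$ is comparable to $r_i$. If also $s(p_i)<r_0$, then $\Sigma$ is unstable in $B(p_i,2s(p_i))$. Among such balls with $r_i$ in a given dyadic range, a definite fraction are pairwise disjoint, so there are at most $C(\Index(\Sigma)+1)$ of them. By \eqref{mono}, at most $C|\Sigma|r_0^{-n}$ exceptional $i$ have $s(p_i)=r_0$. Since $n\geq3$, we can sum over the dyadic ranges:
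\begin{equation}\label{exc}
\sum_{i\text{ exceptional}}r_i^{n-2}\leq CK\rho^{n-2}.
\end{equation}
If $i$ is not exceptional, then $r_i=\rho/100$ and $R=\rho$ on $100B_i$.

Call $i$ \emph{full} if it is exceptional or if $\int_{2B_i}\cE\geq\tau r_i^{n-2}$. For full $i$, let $\varphi_i$ be a cutoff equal to $1$ on $2B_i$ and supported in $3B_i$. For the other $i$, let $P_i$ be the union of the components $P$ of $\Sigma\cap2B_i$ with
\[
|P\cap\{u>0\}|\geq\delta r_i^n,
\]
and let $\varphi_i$ be $1_{P_i}$ times a cutoff equal to $1$ on $B_i$ and supported in $2B_i$. Set
\[
\varphi=\max_i\varphi_i,\qquad X(\rho)=\int\varphi^2\cE<\infty.
\]
Then $|\nabla\varphi|\leq C/R$, and \eqref{exc} gives
\begin{equation}\label{full}
\tau\sum_{i\text{ full}}r_i^{n-2}\leq CX(\rho)+CK\rho^{n-2}.
\end{equation}

Test Lemma \ref{gap} with $u\varphi^2$. On $\{0<u<1\}$ we have $\nabla\log W=\nabla\log R-(\log2)\nabla u$. So the derivative of $u$ contributes $\varphi^2|\nabla u|^2$ with the favourable sign, and $|\nabla\log W|^2\leq C\cE+C|\nabla\log R|^2$ on this set. Young's inequality gives
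\[
X(\rho)\leq C\int_{\{\varphi>0\}}\cS+C\int u^2|\nabla\varphi|^2+C\int_{\{0<u<1\}}|\nabla\log R|^2.
\]
By \eqref{band} and \eqref{exc} it follows that
\begin{equation}\label{basic}
X(\rho)\leq C\int_{\{\varphi>0\}}\cS+C\int u^2|\nabla\varphi|^2+C\Lambda K\rho^{n-2}.
\end{equation}
The set $\{\varphi>0\}$ is covered by the balls $3B_i$ with $i$ full and the sets $P_i$ with $i$ not full.

\emph{Step 2: the term $\cS$ on full balls.} For any $i$, apply stability to $1-u$ times a cutoff between $6B_i$ and $12B_i$. With \eqref{band} and the definition of $\cE$, this gives
\[
\int_{6B_i}(1+|A|^2)\leq C\int_{12B_i}\cE+C\Lambda r_i^{n-2}.
\]
Since $W\leq Cr_i/\Lambda$ on $3B_i\cap\{u>0\}$, Lemma \ref{stable}(a) yields
\begin{equation}\label{source}
\int_{3B_i}\cS\leq C\Lambda^{-2-\gamma}\int_{12B_i}\cE+C\Lambda^{-\gamma/2}\tau r_i^{n-2}.
\end{equation}
The set $\Sigma\cap12B_i$ is covered by a bounded number of balls $B_j$. On each of them either $\varphi=1$ or $\int_{B_j}\cE\leq\tau r_j^{n-2}$. Hence $\int_{12B_i}\cE\leq\int_{12B_i}\varphi^2\cE+C\tau r_i^{n-2}$, and \eqref{full} gives
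\begin{equation}\label{est1}
\sum_{i\text{ full}}\int_{3B_i}\cS\leq C\Lambda^{-\gamma/2}\big(X(\rho)+K\rho^{n-2}\big).
\end{equation}

\emph{Step 3: the term $\cS$ on the sets $P_i$.} Let $i$ be not full; this forces $200\rho\leq r_0$. Write $r=r_i=\rho/100$ and $\ell=\rho/\Lambda$, and use primes for the objects at scale $100\rho$. On $32B_i$ we have $R'=100\rho$. So on this ball $u'=1$ wherever $W\leq50\ell$, and $\cE\leq C\cE'$. Every $B_j'$ that meets $32B_i$ has radius $\rho$, and then $32B_i\subset2B_j'$.

We claim that there is a union $U_i\supset P_i$ of components of $\Sigma\cap16B_i$ such that
\begin{equation}\label{claim}
\varphi'=1\ \text{ on }U_i,\qquad\int_{P_i}\cS\leq C\Lambda^{-\gamma/2}\int_{32B_i}(\varphi')^2\cE'.
\end{equation}

Suppose first that $\int_{32B_i}\cE'\geq\tau\rho^{n-2}$. Then a ball $B'_j$ containing $p_i$ is full, so $\varphi'=1$ on $32B_i$. The claim follows from \eqref{source}, with $U_i=\Sigma\cap16B_i$.

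Suppose now that $\int_{32B_i}\cE'<\tau\rho^{n-2}$. Apply Lemma \ref{separation} in $32B_i$ to $f=[2\ell/W]$. We can take $E=C\tau$ and, by \eqref{band}, $a=C\Lambda$. Thus $\mu\leq C\Lambda^{-\gamma/4}$. If $\Lambda$ is large in terms of $\delta$, we obtain a union $U$ of components of $\Sigma\cap16B_i$ with
\begin{equation}\label{split}
|U\cap\{W\geq2\ell\}|+|((\Sigma\cap16B_i)\setminus U)\cap\{W\leq\ell\}|<\delta r^n.
\end{equation}
In particular $P_i\subset U$. Let $U_i$ be the union of the components of $U$ that meet $P_i$.

Let $P$ be one of these components. By \eqref{mono} and \eqref{split}, if $\delta$ is small then
\[
|P\cap\{W<2\ell\}|\geq(c-\delta)r^n\geq\delta\rho^n.
\]
Given $x\in P$, choose $B_j'\ni x$. The component of $\Sigma\cap2B_j'$ through $x$ contains $P$. So either $j$ is full or $x\in P_j'$, and in both cases $\varphi'(x)=1$.

Next let $h=[W/(2\ell)]$. By \eqref{split} and Lemma \ref{support},
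\[
r^{-2}\int_{U_i\cap8B_i}h^2\leq C\int_{U_i}|\nabla h|^2\leq C\int_{U_i}\cE'.
\]
Apply stability to $h1_{U_i}$ times a cutoff between $4B_i$ and $8B_i$, and note that $1+|A|^2\leq\cE'$ where $h<1$. We obtain $\int_{U_i\cap4B_i}(1+|A|^2)\leq C\int_{U_i}\cE'$. Lemma \ref{stable}(a) now gives $\int_{P_i}\cS\leq C\Lambda^{-2-\gamma}\int_{U_i}\cE'$, which proves \eqref{claim}. Summing over $i$,
\begin{equation}\label{est2}
\sum_{i\text{ not full}}\int_{P_i}\cS\leq C\Lambda^{-\gamma/2}X(100\rho).
\end{equation}

\emph{Step 4: the cutoff term.} Suppose that $x\in B_j$ and $0<\varphi(x)<1$. Then $j$ is not full and $x\notin P_j$. Let $V_j$ be the union of the components of $\Sigma\cap2B_j$ that contain such a point. Lemma \ref{support}, applied to $u$ on each of these components, gives
\[
\int u^2|\nabla\varphi|^2\leq C\sum_jr_j^{-2}\int_{V_j\cap B_j}u^2\leq C\delta^{2/n}\sum_j\int_{V_j}\cE.
\]
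If $B_j$ meets $3B_i$ for some full $i$, we use $\int_{V_j}\cE\leq\tau r_j^{n-2}$ and \eqref{full}. Otherwise each component of $V_j$ meets some $P_i$. It is connected and contained in $16B_i$, so it lies in $U_i$. Hence $\int_{V_j}\cE\leq C\int_{V_j}(\varphi')^2\cE'$. Altogether
\begin{equation}\label{est3}
\int u^2|\nabla\varphi|^2\leq C\delta^{2/n}\big(X(\rho)+X(100\rho)+K\rho^{n-2}\big).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{basic}, \eqref{est1}, \eqref{est2} and \eqref{est3},
\[
X(\rho)\leq C\big(\delta^{2/n}+\Lambda^{-\gamma/2}\big)\big(X(\rho)+X(100\rho)\big)+C\Lambda K\rho^{n-2}.
\]
The term $X(100\rho)$ is absent when $200\rho>r_0$, since every $i$ is then full. We now fix $\delta$ and $\Lambda$ so that
\[
X(\rho)\leq\tfrac12\,100^{2-n}X(100\rho)+CK\rho^{n-2}.
\]
Finitely many iterations give $X(\rho)\leq CK\rho^{n-2}$ for all $\rho\leq r_0$.

Split $\Sigma\cap D$ into three parts. On $\{u=\varphi=1\}$ we have $\cE\geq1+H/\rho$, so this set has area at most $CK\rho^{n-1}/(\rho+H)$. By \eqref{band} and \eqref{exc}, the set $\{u<1\}\cap D$ has area at most
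\[
CK\rho^n+|\{W\geq\rho/(2\Lambda)\}\cap D|.
\]
Finally, a point of $\{\varphi<1\}\cap D$ lies in some $B_j$ with $j$ not full, and outside $P_j$. By \eqref{mono}, at least half of its component in $\Sigma\cap2B_j$ lies in $\{W\geq\rho/\Lambda\}$. So this last part has area at most $C|\{W\geq\rho/\Lambda\}\cap D_{\rho/2}|$. The proposition follows from Lemma \ref{thick} and $\rho(\rho+H)\leq1$.
\end{proof}

\begin{theorem}\label{main}
Let $M^{n+1}$, $n\geq3$, be closed, and let $\Sigma=\partial\Omega$ be a smooth embedded boundary whose constant mean curvature satisfies \eqref{hyp}. Then
\[
\Index(\Sigma)+1\geq c\left(H\,\frac{|\Sigma|^{n}}{|\Omega|^{n-1}}+\frac{|\Sigma|^{n-1}}{|\Omega|^{n-2}}\right).
\]
\end{theorem}

\begin{proof}
Write $k=\Index(\Sigma)+1$. Since $r_0(r_0+H)\geq c$, we have
\[
r_0^{-n}\frac{\rho^{n-1}}{\rho+H}\leq C\Big(\frac\rho{r_0}\Big)^{n-2}.
\]
So by Proposition \ref{key} there is $\rho_0=c/(1+H)$ such that
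\begin{equation}\label{final}
|\Sigma\cap D|\leq C_1\frac{|\Omega\cap D_\rho|}\rho+C_1k\frac{\rho^{n-1}}{\rho+H}+\frac{|\Sigma|}4\qquad\text{for }\rho\leq\rho_0.
\end{equation}
If $\rho=4C_1|\Omega|/|\Sigma|$ is at most $\rho_0$, the theorem follows from \eqref{final} with $D=M$.

Otherwise $|\Sigma|\leq C(1+H)|\Omega|$, and it suffices to prove that $(1+H)^n|\Sigma|\leq Ck$. This is clear for bounded $H$, because $|\Omega|\leq|M|$.

For large $H$, cover $M$ with bounded overlap by balls of radius $L/H$, where $L$ is a large constant. Take functions $\zeta_j$ supported in these balls with $\sum\zeta_j^2=1$ and $\sum|\nabla\zeta_j|^2\leq CH^2/L^2$. Let $D$ be the union of those balls in which $\Sigma$ is unstable; there are at most $Ck$ of them. Since $|A|^2+\Ric_M(N,N)\geq H^2/(2n)$, summing $Q(\zeta_j)\geq0$ over the remaining balls gives $|\Sigma\setminus D|\leq CL^{-2}|\Sigma|$. Fix $L$ so that $|\Sigma\cap D|\geq|\Sigma|/2$. As $|D_{\rho_0}|\leq CkH^{-n-1}$, inequality \eqref{final} with $\rho=\rho_0$ gives $|\Sigma|\leq CkH^{-n}$.
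\end{proof}

Using $|\Omega|\leq|M|$ we obtain the area estimate.

\begin{corollary}\label{area}
Let $M^{n+1}$, $n\geq3$, be closed and let $H_0>0$. Every smooth embedded boundary $\Sigma$ with constant mean curvature $H\geq H_0$ satisfies
\[
|\Sigma|\leq C(M,H_0)\left(\frac{\Index(\Sigma)+1}H\right)^{1/n}.
\]
\end{corollary}

\section{Applications}

\subsection*{CMC hypersurfaces in flat tori}

We show that Corollary \ref{area} has the right order. The examples consist of two nearby hyperplanes joined by a lattice of catenoidal necks. They are higher dimensional versions of surfaces found by Ritor\'e \cite{Rit}. The gluing method is standard; compare Butscher--Pacard \cite{BP}.

\begin{lemma}\label{glue}
Let $n\geq3$ and $T^n=\real^n/\Z^n$. For every small $h>0$ there is a closed connected embedded boundary in $T^n\times\real$ that has mean curvature $h$, lies in $\{|x_{n+1}|\leq Ch^{1/(n-1)}\}$, has area between $1$ and $3$, and satisfies $\int|A|^n\leq C$.
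\end{lemma}

\begin{proof}
The catenoid in $\real^{n+1}$ is given by $|x_{n+1}|=\psi(|x|)$, $|x|\geq1$, where
\[
\psi(r)=\int_1^r\frac{dt}{\sqrt{t^{2n-2}-1}}=a-\frac{r^{2-n}}{n-2}+O(r^{4-3n}),\qquad a>0.
\]
Let $\omega=|S^{n-1}|$ and let $\Gamma$ solve $\Delta\Gamma=\omega(1-\delta_0)$ on $T^n$. Normalize $\Gamma$ so that the smooth even function $\Gamma_0=\Gamma-|x|^{2-n}/(n-2)$ is $O(|x|^2)$ near $0$. Let $d$ be the distance to $0$ in $T^n$, and let $\eta$ be a cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. For small $\varepsilon>0$ set
\[
f=\begin{cases}\varepsilon\psi(d/\varepsilon)-\varepsilon^{n-1}\eta(d/\varepsilon)\Gamma_0,&\varepsilon\leq d\leq1/8,\\
\varepsilon a-\varepsilon^{n-1}\Gamma,&d\geq1/4.\end{cases}
\]
On $1/8\leq d\leq1/4$ the two expressions differ by $O(\varepsilon^{3n-3})$, and we interpolate between them with a radial cutoff. The graphs of $\pm f$ form a smooth embedded hypersurface $S_\varepsilon$. Expanding the mean curvature operator shows that its inward mean curvature is
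\[
\omega\varepsilon^{n-1}+O\big(\varepsilon^{n-1}(\varepsilon/d)^{2n-2}\big),
\]
with the corresponding bounds on derivatives at scale $d$.

We work with functions on $S_\varepsilon$ that are invariant under $x\mapsto-x$ and under $x_{n+1}\mapsto-x_{n+1}$. Let $\|\cdot\|_{j,\nu}$ be the supremum of $d^\nu$ times the scale invariant $C^{j,1/2}$ norm on intrinsic balls of radius $d/10$. Fix a point $x_*$ of $S_\varepsilon$ over the centre $(\frac12,\dots,\frac12)$, and let $L=\Delta+|A|^2$. We claim that, for $\lambda\in\real$ and $w(x_*)=0$,
\begin{equation}\label{linear}
\|w\|_{2,1/2}+|\lambda|\leq C\|Lw-\lambda\|_{0,5/2},
\end{equation}
uniformly for small $\varepsilon$.

If not, the Schauder estimates give a sequence $\varepsilon\to0$ with $\sup d^{1/2}|w|+|\lambda|=1$ along which the right hand side tends to zero. A limit on $T^n\setminus\{0\}$ satisfies $\Delta w=\lambda$, and the singularity is removable because $1/2<n-2$. So the limits of $\lambda$ and $w$ vanish, and the supremum is attained at points where $d\to0$. Rescale by $d$ at these points. One possible limit is a nonzero harmonic function on $\real^n\setminus\{0\}$ bounded by $|x|^{-1/2}$, which does not exist. The other is a nonzero invariant Jacobi field on the catenoid that decays at both ends. But the decaying Jacobi fields of the catenoid are those generated by horizontal translations (see \cite{FP}), and these are odd in $x$. This proves \eqref{linear}. The map $(w,\lambda)\mapsto Lw-\lambda$ on $\{w(x_*)=0\}\times\real$ has Fredholm index zero, so it is an isomorphism.

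We now require the normal graph of $w$ to have mean curvature $\omega\varepsilon^{n-1}+\lambda$. The initial error has norm $O(\varepsilon^{n+3/2})$ in $\|\cdot\|_{0,5/2}$. Since $|A|\leq C/d$ and $d\geq\varepsilon$, the nonlinear part $\mathcal N$ of the mean curvature operator satisfies
\[
\|\mathcal N(w)-\mathcal N(\tilde w)\|_{0,5/2}\leq C\varepsilon^{-3/2}\big(\|w\|_{2,1/2}+\|\tilde w\|_{2,1/2}\big)\|w-\tilde w\|_{2,1/2}
\]
on the ball of radius $C\varepsilon^{n+3/2}$. The contraction principle gives a solution $(w,\lambda)$ of size $O(\varepsilon^{n+3/2})$ that depends continuously on $\varepsilon$. Its graph is embedded, and its mean curvature $\omega\varepsilon^{n-1}(1+o(1))$ takes every small positive value. Its area tends to $2$ and its height is $O(\varepsilon)$. Finally $|A|\leq C\varepsilon/d^2$ on it, which bounds $\int|A|^n$.
\end{proof}

\begin{theorem}\label{sharp}
Let $n\geq3$ and $H>0$. There are $c,C>0$ such that, for all large $k$, the supremum of the areas of connected embedded boundaries in $\real^{n+1}/\Z^{n+1}$ with mean curvature $H$ and index at most $k$ lies between $ck^{1/n}$ and $Ck^{1/n}$.
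\end{theorem}

\begin{proof}
The upper bound is Corollary \ref{area}. In the rest of the proof, constants may depend on $H$.

Let $b$ be a large even integer and $j=b^2+1$. Let $\Pi$ be the hyperplane spanned by $e_3,\dots,e_{n+1}$ and the primitive lattice vector $(b^2-1)e_1+2be_2$, which has length $j$. The lattice $\Pi\cap\Z^{n+1}$ is isometric to $j\Z\times\Z^{n-1}$, and consecutive integer translates of $\Pi$ are at distance $1/j$.

For a large integer $m$, take the hypersurface of Lemma \ref{glue} with $h=H/m$. Lift it to $\real^{n+1}$, scale it by $1/m$ and place it along $\Pi$. The result has mean curvature $H$, is invariant under $\Pi\cap\Z^{n+1}$, and lies within distance $Cm^{-n/(n-1)}$ of $\Pi$. Choose $m$ comparable to $j^{(n-1)/n}$ so that this distance is less than $1/(2j)$. We obtain a connected embedded boundary $\Sigma$ in the torus, made of $jm^n$ period cells, with
\[
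j\leq|\Sigma|\leq3j,\qquad\int|A|^n\leq Cjm^n\leq Cj^n.
\]

The Cwikel--Lieb--Rozenblum inequality, in the form of \cite{LY,LS}, states that the Sobolev inequality \eqref{MS2} implies that $-\Delta+(1+H)^2-V$ has at most $C\int V^{n/2}$ negative eigenvalues for every $V\geq0$. With $V=|A|^2+(1+H)^2$ this gives $\Index(\Sigma)\leq Cj^n$. Consecutive admissible values of $j$ have bounded ratio, so the lower bound holds for all large $k$.
\end{proof}

\subsection*{Minimal hypersurfaces in positive Ricci curvature}

For minimal hypersurfaces the assumption that $\Sigma$ bounds a region can be dropped.

\begin{corollary}\label{minimal}
Let $M^{n+1}$, $n\geq3$, be closed with $\Ric_M>0$. Every closed embedded minimal hypersurface $\Sigma$ of Morse index $k$, whether one-sided or two-sided, satisfies
\[
|\Sigma|\leq C(M)(k+1)^{1/(n-1)}.
\]
\end{corollary}

\begin{proof}
The universal cover of $M$ is compact, and in it the preimage $\tilde\Sigma$ of $\Sigma$ bounds a region. When $H=0$, the index enters the proof of Theorem \ref{main} only through \eqref{exc}. There it bounds the size of families of small unstable balls with comparable radii and bounded overlap. Such a family for $\tilde\Sigma$ projects to a family of the same kind for $\Sigma$, with the overlap multiplied by at most the degree of the cover. Hence Theorem \ref{main} holds for $\tilde\Sigma$ with $C(k+1)$ on the left hand side, and $|\Sigma|^{n-1}\leq C(k+1)$.
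\end{proof}

\end{document}
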